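\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{Lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp asymptotics of K\"ahler-Ricci flow singularities]{The rates at which the K\"ahler-Ricci flow approaches a non-compact shrinking soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

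\begin{abstract}
We prove that a K\"ahler-Ricci flow singularity modelled in holomorphic charts on a non-compact shrinking soliton has a complete asymptotic expansion. The possible finite rates of convergence form an explicit part of the shifted spectrum of the drift Laplacian. Each of them occurs on a projective manifold, and the slowest is generic. On surfaces the hypothesis on charts is automatic. For the soliton on the blowup of $\IC\times\IP^1$, the optimal rate is $(T-t)^{\beta_*}$ with $0<\beta_*<1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Shrinking solitons describe finite time singularities of the K\"ahler-Ricci flow to leading order. Bamler, Cifarelli, Conlon, and Deruelle \cite{BCCD} found the last two-dimensional example, on the blowup $\Bl_x(\IC\times\IP^1)$, as a parabolic blowup limit of a toric flow on $\Bl_x(\IP^1\times\IP^1)$. Their convergence comes from a compactness argument. It holds up to unspecified diffeomorphisms and carries no rate.

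The leading order picture has since been filled in. The curvature hypothesis in the classification of \cite{BCCD} is unnecessary \cite{LW2}, and all finite time singularities on compact K\"ahler surfaces are of Type I \cite{CHM,CCHZ,XZ}. In every dimension, shrinking K\"ahler-Ricci solitons are Fano fibrations \cite{SZ} with bounded scalar curvature \cite{LZ}, and the scalar curvature of the flow obeys a Type I bound \cite{JS}. Convergence to compact solitons goes back to Tian-Zhu \cite{TZhu}, and Stolarski \cite{Sto} realised asymptotically conical solitons as singularities of closed Riemannian flows. The work closest to ours is that of Chen-Hallgren-Lavoyer \cite{CHL}. They show that holomorphic approximation by an asymptotically conical soliton forces convergence of K\"ahler potentials in a fixed holomorphic gauge. The soliton of \cite{BCCD} is not asymptotically conical.

In this paper we determine the behaviour beyond leading order. We find the optimal rate of convergence, all other finite rates, and the full expansion, and we show that finitely many terms of the expansion can be prescribed at will. The soliton may be any non-flat non-compact one in any dimension. No curvature bound or symmetry is assumed.

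\subsection{Main results}
We first fix the terminology. A \emph{shrinker} is a complete K\"ahler manifold $(X^n,J,g,\omega)$ with a function $f$ such that $\Ric_g+\nabla^2f=g$. Throughout, $X$ is non-compact and non-flat. Set
\[
V=\tfrac12\nabla f,\qquad D_r=\exp((\log r)V),\qquad \Delta=\tr_\omega\ddb,\qquad L=\Delta-V,
\]
and normalise $f$ by $Lf=-f$. The forms $\omega_X(t)=|t|D_{1/|t|}^*\omega$, $t<0$, solve the K\"ahler-Ricci flow $\partial_t\omega=-\Ric(\omega)$. We always write $\tau=-\log|t|$.

By \cite{SZ}, $X$ is simply connected, and there is a projective morphism $\pi=(x_1,\dots,x_N):X\to\IC^N$ with connected fibres for which $-K_X$ is relatively ample. The torus $\IT$ generated by $JV$ acts algebraically, each $x_a$ is a $\IT$-eigenfunction, and $Vx_a=\lambda_ax_a$ with $\lambda_a>0$. We write $X_o=\pi^{-1}(0)$.

Let $\nu$ be the probability measure proportional to $e^{-f}\omega^n$. On $L^2(\nu)$ the operator $-L$ has discrete spectrum \cite{ChZ}. Denote its real eigenspaces by $E_\lambda$ and the projections onto them by $\pr_\lambda$. Define
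\[
\Sigma=\{\lambda-1\;:\;JV\theta=ib\theta\text{ for some }0\ne\theta\in E_\lambda\otimes\IC\text{ and }|b|<\lambda-1\},
\qquad \beta_*=\min\Sigma .
\]
This set is infinite because the $\IT$-invariant functions form an infinite-dimensional space. Let $\mathcal B$ be the discrete set of finite sums of the numbers $\lambda-1$, where $\lambda>1$ is an eigenvalue.

Let $\omega_M(t)$, $t\in[t_0,0)$, be a K\"ahler-Ricci flow on a compact manifold $M$. We call $X$ a \emph{blowup limit at $q\in M$} if there are $r_i\to0$ and embeddings $\psi_i$ of an exhaustion of $X$ into $M$, with $\psi_i^{-1}(q)$ bounded, such that
\[
r_i^{-1}\psi_i^*\omega_M(r_it)\to\omega_X(t),\qquad\psi_i^*J_M\to J\qquad\text{in }C^\infty_{\rm loc}(X\times(-\infty,0)).
\]
The limit is \emph{holomorphic} if the $\psi_i$ can be taken holomorphic with $q\in\psi_i(X_o)$. A \emph{chart} is a holomorphic open embedding $\iota$ of a neighbourhood of $X_o$ into $M$ with $q\in\iota(X_o)$. It determines the rescaled metrics
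\[
\omega_\tau=|t|^{-1}(\iota\circ D_{|t|})^*\omega_M(t).
\]
The flow has \emph{exact rate $\beta$} if the following two conditions hold. Some chart gives $\omega_\tau-\omega=O(|t|^\beta)$ in $C^\infty_{\rm loc}$. No $r_i\to0$ and smooth embeddings $\psi_i$ with $\psi_i^{-1}(q)$ bounded give $r_i^{-1}\psi_i^*g_M(-r_i)-g=o(r_i^\beta)$ in $C^2_{\rm loc}$.

\begin{mtheorem}[Expansion and rate]\label{A}
Suppose that $X$ is a holomorphic blowup limit of a compact K\"ahler-Ricci flow at $q$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There is a chart in which $\omega_\tau=\omega+\ddb v(\tau)$, where $v$ has an asymptotic expansion
\begin{equation}\label{expansion}
v(\tau)\sim\sum_{\beta\in\mathcal B}e^{-\beta\tau}p_\beta(\tau)\qquad\text{in }C^\infty_{\rm loc}(X).
\end{equation}
The $p_\beta$ are polynomials in $\tau$ with coefficients in $C^\infty\cap L^2(\nu)$. They are determined recursively by the \emph{data} $a_\lambda=\pr_\lambda p_{\lambda-1}(0)\in E_\lambda$, $\lambda>1$.
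\item Either the flow has exact rate $\beta$ for some $\beta\in\Sigma$, or for every $k$ some chart gives $\omega_\tau-\omega=O(|t|^k)$. In particular, some chart always gives $\omega_\tau-\omega=O(|t|^{\beta_*})$.
\end{enumerate}
\end{mtheorem}

The proof works with potentials on regions that reach the singular time. The non-decaying modes of the linearised flow come from pluriharmonic functions and automorphisms. We remove them by an improvement of flatness argument in the manner of Savin \cite{Sav} and Chiu-Sz\'ekelyhidi \cite{CS}. The flow may also become singular along the lateral boundary of these regions, so pseudolocality is not available. We use instead a barrier built from the flow of $V$ by Kiselman's minimum principle \cite{Kis}. The expansion then follows by a bootstrap in weighted spaces of the type used by Foias-Saut \cite{FS}.

The next result shows that Theorem \ref{A} is sharp. Compare \cite{Str} for spherical singularities of the mean curvature flow.

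\begin{mtheorem}[Every rate occurs and the slowest is generic]\label{B}
Let $X$ be any non-compact non-flat shrinker.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item There is a projective manifold $M$ with the following property. For every $\Lambda$ and all $a_\lambda\in E_\lambda$, $1<\lambda\le\Lambda$, some K\"ahler-Ricci flow on $M$ has an expansion \eqref{expansion} with these data. In particular, every $\beta\in\Sigma$ is the exact rate of a flow on $M$.
\item On any compact manifold, fix a K\"ahler class and a point $q$. The set $\mathcal U$ of initial metrics in this class for which $X$ is a holomorphic blowup limit at $q$ is open in $C^\infty$. Those with exact rate $\beta_*$ form an open dense subset of $\mathcal U$.
\end{enumerate}
\end{mtheorem}

In two dimensions no hypothesis on the embeddings is needed.

\begin{mtheorem}[Surfaces]\label{C}
If $n=2$, then every non-compact non-flat blowup limit is holomorphic. Moreover:
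\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For $\IC\times\IP^1$ we have $\Sigma=\{1,\frac32,2,\dots\}$.
\item For the soliton on $\Bl_x(\IC\times\IP^1)$ we have $0<\beta_*<1$, and one can take $M=\Bl_x(\IP^1\times\IP^1)$ in Theorem \ref{B}\textnormal{(i)}.
\end{enumerate}
\end{mtheorem}

By the Type I bound and \cite{EMT}, these theorems cover every finite time singularity on a compact K\"ahler surface that does not shrink to a point. Consider in particular a K\"ahler class used in \cite{BCCD}, with singular time $T$. The identification of the limit in the last lemma of that paper uses only the class and the Type I bound. Thus, for \emph{every} initial metric in the class, the flow converges along the exceptional curve to the soliton on $\Bl_x(\IC\times\IP^1)$ in one fixed chart, with error $O((T-t)^{\beta_*})$. For an open dense set of initial metrics, no choice of diffeomorphisms does better. At the smooth fibres the error is $O(T-t)$, which is strictly smaller.

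The second alternative in Theorem \ref{A}(ii) occurs for the product of a flat torus and a round sphere. We do not decide whether it can occur for a soliton that is not a product; for compact limits see \cite{Kot}. For $n\ge3$ we do not treat blowup limits that are not holomorphic.

\section{Proof of Theorem \ref{A}}

Write $R=\tr_\omega\Ric$ and $|\partial u|^2=\frac12|\nabla u|^2$. We use the following results. A shrinker satisfies $0\le R\le C$ \cite[Theorem 1.1]{LZ} and is non-collapsed \cite{LW1}. Its potential grows quadratically and its volume polynomially \cite{CZ}. A compact K\"ahler-Ricci flow on $[t_0,0)$ satisfies $|R|\le C/|t|$ \cite[Theorem 1.1]{JS}.

Let $\Box=\partial_t-\Delta_{\omega_X(t)}$ and $F=|t|(f+n)\circ D_{1/|t|}$. The soliton identities read
\begin{equation}\label{F}
\partial_tF=-|t|R_{\omega_X(t)},\qquad\Box F=-n,\qquad|\partial F|^2=VF\le F.
\end{equation}
Hence $F$ decreases as $t\to0$ to a continuous proper function $\rho\ge0$ with
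\[
\rho\le F\le\rho+C|t|,\qquad\rho\circ D_r=r\rho .
\]
The zeros of $\rho$ are the points with bounded $V$-orbit, so $\rho^{-1}(0)=X_o$. Put $\Omega_r=\{\rho<r\}$ and $P_r=\Omega_r\times[-r,0)$.

We identify a volume form with its density in local holomorphic coordinates and set $\Phi(t)=-|t|\log D_{1/|t|}^*(e^{-f}\omega^n)$. Since $\operatorname{div}_\nu V=-f$,
\begin{equation}\label{Phi}
\ddb\Phi=\omega_X(t),\qquad\partial_t\Phi=\log\big((\ddb\Phi)^n/|t|^n\big).
\end{equation}
The difference $\Phi(t)-|t|\Phi(-1)$ is a global function. The bound on $R$ gives
\begin{equation}\label{Phirho}
\Phi(t)-|t|\Phi(-1)=\rho+O\big(|t|(1+\tau)\big)\qquad\text{on compact sets, for }t\ge-1 .
\end{equation}
In particular $\rho$ is plurisubharmonic.

By a \emph{solution} we mean a smooth function $u$ with $\omega_X(t)+\ddb u>0$ and
\begin{equation}\label{MA}
\partial_tu=\log\frac{(\omega_X(t)+\ddb u)^n}{\omega_X(t)^n}.
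\end{equation}
Solutions satisfy $\Box u\le0$ and obey the comparison principle. They are preserved by adding pluriharmonic functions, by the rescaling $u_r(x,t)=r^{-1}u(D_rx,rt)$, and by local biholomorphisms $\gamma$, which act by
\[
\gamma\cdot u=u\circ\gamma+k_\gamma,\qquad k_\gamma=\gamma^*\Phi-\Phi .
\]
Here $\gamma^*\Phi$ is defined by pulling back the volume form. Note that $(\gamma\cdot u)_r=(D_r^{-1}\gamma D_r)\cdot u_r$. We call $u$ \emph{normalised} if $\sup_{P_r}|u|=o(r)$ as $r\to0$.

The first lemma replaces a curvature hypothesis. Related bounds appear in \cite{LZ}.

\begin{Lemma}\label{poly}
There are $c>0$ and $K\ge1$ such that, with $\ell=c(1+\rho)^{-K}$, the injectivity radius of $g$ is at least $\ell$ and $|\nabla^k\Rm|\le C_k\ell^{-k-2}$ for all $k$.
\end{Lemma}

\begin{proof}
Choose $A$ with $F\le A-1$ on $\Omega_3\times[-1,0)$, and work on $\overline\Omega_A$. The parabolic Schwarz inequality for $S=\tr_{\omega_X(t)}\omega$ is $\Box\log S\le C_0S$. Let $\phi=(\Phi(t)-\rho)/|t|-\Phi(-1)$. By \eqref{Phi} and \eqref{Phirho},
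\[
|\phi|+|t||\partial_t\phi|\le C(1+\tau),\qquad\ddb\phi\le|t|^{-1}\omega_X(t)-\omega .
\]
Consider
\[
H=\log S-(C_0+1)\phi+2\log(A-F)\qquad\text{on }\{F<A,\ -1\le t\le t_1\}.
\]
At a maximum with $t>-1$ we obtain $S\le C(1+\tau)/|t|+C(A-F)^{-2}$. This is legitimate although $\rho$ is only continuous, because a smooth function touching $\rho$ from above has non-negative complex Hessian. Thus $H\le C(1-\log|t_1|)$, and so $S\le C|t|^{-C}$ on $\Omega_3$.

Since $\omega_X(t)^n\le\omega^n$, the two metrics are equivalent on $\Omega_3$ up to a factor $C|t|^{-C}$. The interior curvature estimate of \cite[Theorem 1.1]{SW} is polynomial in this factor. Hence $|\Rm_{\omega_X(t)}|\le C|t|^{-C}$ on $\Omega_2$, which by self-similarity means $|\Rm_g|\le C(1+\rho)^C$. Shi's estimates and non-collapsing give the rest.
\end{proof}

We shall use the parabolic version \cite{Wan} of Savin's theorem \cite{Sav}. It gives an interior $C^{2,\alpha}$ bound for a sufficiently $C^0$-small solution of a degenerate parabolic equation, provided that zero is a solution and that the operator is smooth and uniformly elliptic near zero. It applies to \eqref{MA} after the right-hand side is truncated below at a level that $\partial_t u$ does not reach. Together with Schauder estimates, it shows that if $|u|\le\eta\le c\ell^2$ on the backward parabolic ball of radius $\ell=\ell(x)$ at $(x,-1)$, then
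\begin{equation}\label{savin}
|\nabla^ku|\le C_k\eta\,\ell^{-k}\qquad\text{on the ball of half the radius.}
\end{equation}

Let $\cS$ be the Fr\'echet algebra of smooth functions with $\nabla^k\varphi\in L^p(\nu)$ for all $k$ and all $p<\infty$. The seminorms $\|L^k\varphi\|_{L^p(\nu)}$ define the same topology. Indeed, elliptic estimates on balls of radius $\ell$ lose only powers of $1+\rho$, and these are absorbed by H\"older's inequality. The semigroup $e^{sL}$ is hypercontractive \cite{BE}. Therefore $E_\lambda\subset\cS$, and for $p\ge2$,
\begin{equation}\label{semigroup}
\|L^ke^{sL}\varphi\|_{L^p}\le Ce^{-\mu s}\|L^k\varphi\|_{L^p}\qquad\text{if }\varphi\perp E_\lambda\text{ for all }\lambda<\mu .
\end{equation}

The torus $\IT$ splits $E_\lambda\otimes\IC$ into functions $\theta$ of \emph{frequency} $b$, meaning $JV\theta=ib\theta$. The weighted $\bar\partial$-Laplacian is $-L+iJV$. Integration by parts and the weighted Bochner formula give
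\begin{equation}\label{bochner}
\|\bar\partial\theta\|^2=(\lambda-b)\|\theta\|^2,\qquad
\|\bar\partial\nabla^{1,0}\theta\|^2=(\lambda-b)(\lambda-b-1)\|\theta\|^2 .
\end{equation}
So there are three cases: $b=\lambda$ and $\theta$ is holomorphic; $b=\lambda-1$ and $\nabla^{1,0}\theta$ is holomorphic; or $b<\lambda-1$. This is the computation behind Matsushima's theorem; cf.\ \cite{EZ}.

A holomorphic function $h$ has \emph{degree} $\lambda$ if $Vh=\lambda h$. In that case $|h|\le C\rho^\lambda$ and $h\in E_\lambda\otimes\IC$. Let $\cH$ be the span of the real parts of holomorphic functions of degree at most one. Let $\cK$ be the space of $\IT$-invariant elements of $E_1$. After conjugation we may take $b\ge0$ in \eqref{bochner}, whence
\[
\textstyle\bigoplus_{\lambda\le1}E_\lambda=\cH\oplus\cK .
\]

For $\kappa\in\cK$, the field $\nabla\kappa$ is holomorphic and commutes with $V$. It acts linearly on the finite-dimensional space of holomorphic functions of each degree. Since $\pi$ is proper, $\nabla\kappa$ is complete. The field $J\nabla\kappa$ is Killing and preserves $f$, so it preserves $\cK$. These fields therefore generate a Lie group $\mathcal G$ commuting with $D_r$. Put $e_\kappa=\exp(\frac12\nabla\kappa)$. Near the identity, each element of $\mathcal G$ is uniquely the product of some $e_\kappa$ with $\kappa$ small and an isometry preserving $f$. Write $\kappa_t=|t|\kappa\circ D_{1/|t|}$.

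\begin{Lemma}\label{gauge}
If $\|\kappa\|\le1$, then $|k_{e_\kappa}|+|\kappa_t|\le C\|\kappa\|(\rho+|t|)$ and $|\rho\circ e_\kappa-\rho|\le C\|\kappa\|\rho$.
\end{Lemma}

\begin{proof}
By homogeneity we may work where $\rho+|t|\le1$. There $k_{e_\kappa}$ is uniformly bounded for $\|\kappa\|\le2$, by \eqref{Phirho}. The derivative of $s\mapsto k_{e_{s\kappa}}$ is $\kappa_t\circ e_{s\kappa}$, which is non-decreasing in $s$. A bounded convex function is uniformly Lipschitz on a smaller interval, and this gives the first bound. Letting $t\to0$ gives the second.
\end{proof}

Next we construct the barriers. For $r>0$ and $t\in[-r,0)$ put
\[
G=F+r+(n+1)(t+r),\qquad\text{so that}\qquad\rho+r\le G\le C(\rho+r).
\]

\begin{Lemma}\label{barrier}
We have $\Box G^2\ge0$. For each $\delta>0$ there is a smooth subsolution $\underline u\ge-\delta G^2$ of \eqref{MA} such that $\underline u\le-\frac\delta2(\rho+r)^2$ wherever $\delta(\rho+r)\le\frac14$.
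\end{Lemma}

\begin{proof}
By \eqref{F}, $\Box G=1$ and $|\partial G|^2=VG\le G$. The first assertion follows.

Set $G_s=G\circ D_{e^s}$ and $\omega^s=D_{e^s}^*\omega_X(t)$, and define
\[
\underline u=\min_{s\in\mathbb R}\Big(\int_0^sG_\sigma\,d\sigma+\frac{s^2}{4\delta}\Big).
\]
The integral equals $k_{D_{e^s}}+s\,(n|t|+r+(n+1)(t+r))$. Its complex Hessian is $\omega^s-\omega_X(t)$, and its time derivative is $\log((\omega^s)^n/\omega_X(t)^n)+s$. Its second derivative in $s$ is $|\partial G_s|^2_{\omega^s}\ge0$.

The minimiser is thus unique, depends smoothly on $(x,t)$, and satisfies $s=-2\delta G_s$. At this value of $s$,
\[
\omega_X(t)+\ddb\underline u=\omega^s-\frac{i\partial G_s\wedge\bar\partial G_s}{|\partial G_s|^2_{\omega^s}+(2\delta)^{-1}}>0 .
\]
It follows that
\[
\log\frac{(\omega_X(t)+\ddb\underline u)^n}{\omega_X(t)^n}-\partial_t\underline u
=2\delta G_s-\log\big(1+2\delta|\partial G_s|_{\omega^s}^2\big)\ge0 .
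\]
By convexity the integral is at least $sG$, so $\underline u\ge-\delta G^2$. For $s\le0$ it is at most $se^s(\rho+r)$. The choice $s=-\delta(\rho+r)$ gives the upper bound.
\end{proof}

Fix $\alpha\in(0,\frac12)$ such that $-L$ has no eigenvalue in $(1,p]$, where $p=1+2\alpha$.

\begin{Lemma}\label{linear}
Suppose that $\Box w=0$ and $|w|\le1$ on $\Omega_1\times(-1,0)$. Then there are $h\in\cH$ and $\kappa\in\cK$ of norm at most $C$ with $|w-h-\kappa_t|\le C(\rho+|t|)^p$ on $P_{1/2}$.
\end{Lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $[0,\frac34]$ and to $0$ on $[\frac78,\infty)$. For large $\tau$, the function $z=(\chi(F)w)\circ D_{|t|}$ solves $\partial_\tau z=Lz+e$. The error $e$ is supported in $\{f+n\ge\frac34e^\tau\}$, and $|e|\le Ce^{C\tau}$ by Lemma \ref{poly}. Thus $\|e\|_{L^2(\nu)}$ decays faster than any exponential. Duhamel's formula gives
\[
z=\sum_{\lambda\le1}e^{-\lambda\tau}z_\lambda+O(e^{-p\tau})\quad\text{in }L^2(\nu),\qquad z_\lambda\in E_\lambda,\quad\|z_\lambda\|\le C .
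\]
Write $\sum z_\lambda=h+\kappa$. By interior estimates, $w'=w-h-\kappa_t$ satisfies $|w'|\le C_A|t|^p$ on $P_{1/2}\cap\{F\le A|t|\}$. By Lemma \ref{gauge} it is bounded on $P_{1/2}$. For large $A$, \eqref{F} and $p<2$ give $\Box(F+(n+1)t)^p\ge0$ on $\{F\ge A|t|\}$. The maximum principle on this region completes the proof.
\end{proof}

\begin{Lemma}\label{stable}
There is $\delta_0>0$ such that the following holds. If $u$ is a solution on $P_1$ with $|u|\le\delta\le\delta_0$, then there are $\kappa\in\cK$ and $h\in\cH$ of norm at most $C\delta$ such that $\tilde u=e_\kappa\cdot u-h$ satisfies
\[
|\tilde u|\le C\delta(\rho+|t|)^{1+\alpha}\qquad\text{on }P_{1/2}.
\]
No other pair with $\kappa$ small makes $\tilde u$ normalised.
\end{Lemma}

\begin{proof}
We first claim that, for a fixed small $r$, there are $\kappa,h$ of norm at most $C\delta$ with
\begin{equation}\label{improve}
\sup_{P_r}|e_\kappa\cdot u-h|\le r^{1+\alpha}\delta .
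\end{equation}
Suppose that this fails for solutions $u_j$ with $\delta_j\to0$. By \eqref{savin}, a subsequence of $u_j/\delta_j$ converges locally smoothly to some $w$ as in Lemma \ref{linear}. With $\kappa,h$ from that lemma, put $u_j'=e_{-\delta_j\kappa}\cdot u_j-\delta_jh$. Then $u'_j/\delta_j\to w-h-\kappa_t$ locally uniformly for $t<0$, and $|u_j'|\le C\delta_j$ on $P_{1/2}$ by Lemma \ref{gauge}. So for large $j$,
\[
|u_j'|\le C\delta_jr^{p-2}(\rho+r)^2
\]
on the parabolic boundary of $\Omega_{1/4}\times[-r,0)$, with $C$ independent of $r$. By Lemma \ref{barrier} the same bound holds in the interior, with a larger $C$. Thus $|u_j'|\le C\delta_jr^{1+2\alpha}$ on $P_r$. This is a contradiction if $Cr^\alpha<1$.

Now iterate \eqref{improve}, rescaling by $r$ each time. At step $k$ the correction has size $C\delta r^{k\alpha}$ at its own scale. It is no larger at earlier scales, since $\mathcal G$ commutes with rescaling and $\cH$ has degrees at most one. The corrections therefore converge in $\mathcal G\ltimes\cH$, and at scale $r^k$ those from step $k$ onwards have total size $C\delta r^{k\alpha}$. Lemma \ref{gauge} gives the estimate. The isometric factor of the limit in $\mathcal G$ can be discarded.

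If $(\kappa',h')$ also normalises $u$, put $\gamma=e_\kappa^{-1}e_{\kappa'}$. Then $k_\gamma+h\circ\gamma-h'$ is $o(r)$ on $P_r$. It is a sum of parabolically homogeneous functions of degree at most one, so it vanishes. Hence $\gamma$ is an isometry, and $(\kappa',h')=(\kappa,h)$.
\end{proof}

In particular, every normalised solution is $O((\rho+|t|)^{1+\alpha})$. We now return to the compact flow.

\begin{Lemma}\label{chart}
Suppose that the $\psi_i$ defining a blowup limit are holomorphic. For each large $i$ there are a holomorphic embedding $\iota$ of a neighbourhood of $X_o$ with $\iota(X_o)=\psi_i(X_o)$, and a normalised solution $u$, such that $\iota^*\omega_M(t)=\omega_X(t)+\ddb u$.
\end{Lemma}

\begin{proof}
Let $\Omega\supset\overline\Omega_1$ be the preimage under $\pi$ of a ball centred at $0$. By relative Kodaira vanishing, $H^j(\Omega,\mathcal O)=0$ for $j>0$. So every class in $H^2(\Omega,\mathbb Z)$ comes from a holomorphic line bundle. If this bundle has degree zero on all curves in $X_o$, then a power of it is trivial near $X_o$, by the relative base point free theorem \cite{Nak}. The maps $D_r$ move $\Omega$ into any neighbourhood of $X_o$. Hence finitely many curves $C\subset X_o$ detect all of $H^2(\Omega,\mathbb R)$.

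Let $[\omega_M(0)]$ be the limiting class, and put $\omega_i(t)=r_i^{-1}\psi_i^*\omega_M(r_it)$. Then
\[
[\omega_i(-1)-\omega]=r_i^{-1}\psi_i^*[\omega_M(0)]\longrightarrow0 .
\]
The $\omega_M(t_0)$-area of $\psi_i(C)$ is $[\omega_M(0)]\cdot\psi_i(C)+2\pi|t_0|c_1(X)\cdot C$, which is bounded. So the curves $\psi_i(C)$ represent finitely many homology classes, and $[\omega_M(0)]\cdot\psi_i(C)=0$ for large $i$. Thus $\omega_i(-1)-\omega$ is exact on $\Omega$.

As $H^1(\Omega,\mathcal O)=0$, the open mapping theorem provides functions $u_i(-1)\to0$ in $C^\infty(\Omega)$ with $\ddb u_i(-1)=\omega_i(-1)-\omega$. Extend them by $\partial_tu_i=\log(\omega_i^n/\omega_X^n)$. The two scalar curvature bounds give $|\partial_tu_i|\le C(1+\tau)$ on $P_1$. By dominated convergence in $t$, $\sup_{P_1}|u_i|\to0$. Apply Lemma \ref{stable} and take $\iota=\psi_i\circ e_\kappa\circ D_{1/r_i}$.
\end{proof}

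For a normalised solution $u$, set $v(\tau)=u_{|t|}(\cdot,-1)$. Then $\omega_\tau=\omega+\ddb v$ and
\begin{equation}\label{rescaled}
\partial_\tau v=(L+1)v+Q(v),\qquad Q(v)=\log\frac{(\omega+\ddb v)^n}{\omega^n}-\Delta v .
\end{equation}
An \emph{expansion to order $\sigma$} of a path in $\cS$ is a finite sum of terms $e^{-\beta\tau}p(\tau)$, with $\beta<\sigma$ and $p$ a polynomial with coefficients in $\cS$, plus a remainder that is $O(e^{-\sigma\tau})$ in each seminorm.

\begin{Lemma}\label{ode}
Let $w:[0,\infty)\to\cS$ solve $\partial_\tau w=(L+1)w+y$. Suppose that $y$ has an expansion to order $\sigma$ and that $\sigma+1$ is not an eigenvalue. Then $w$ has an expansion to order $\sigma$, whose exponents are those of $y$ and the numbers $\lambda-1<\sigma$. Its coefficients and remainder are bounded linearly by those of $y$ and by $w(0)$.
\end{Lemma}

\begin{proof}
By \eqref{semigroup}, $L+1+\beta$ is invertible on the orthogonal complement of its kernel in $\cS$. So for a polynomial $\mathsf q$, the equation
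\begin{equation}\label{recursion}
p'-(L+1+\beta)p=\mathsf q
\end{equation}
has exactly one polynomial solution with a given value of $\pr_{\beta+1}p(0)$. Subtracting such solutions, we may assume that $y=O(e^{-\sigma\tau})$. For each of the finitely many $\lambda<\sigma+1$,
\[
\pr_\lambda w(\tau)=e^{(1-\lambda)\tau}c_\lambda-\int_\tau^\infty e^{(\lambda-1)(s-\tau)}\pr_\lambda y(s)\,ds
\]
with $c_\lambda\in E_\lambda$. On the orthogonal complement of these eigenspaces, use Duhamel's formula from $\tau=0$ and \eqref{semigroup}.
\end{proof}

For later use we state the expansion with uniform constants. Fix $A$, let $\delta$ be small, and consider solutions such that
\begin{equation}\label{star}
|u|\le A\delta(1+\rho)^{1+\alpha}\qquad\text{on }\Omega_{2/\delta}\times[-2,0).
\end{equation}
If $u$ is normalised, then $u_r$ satisfies this with $\delta=r^\alpha$ for all small $r$. Let $v$ be the rescaling of the normalisation $\tilde u$. Put $\vartheta=\tau-\log\delta$ and $\hat v=\chi(f/\vartheta^2)v$, where now $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

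\begin{Lemma}\label{expand}
Under \eqref{star}, the path $\hat v$ has an expansion \eqref{expansion} in $\cS$ to every order, with uniform constants. It is determined by the data $a_\lambda$, and
\[
a_\lambda=\pr_\lambda\hat v(0)+O(\delta^2).
\]
The normalising pair $(\kappa,h)$ and the $a_\lambda$ depend continuously on $u$ under locally uniform convergence.
\end{Lemma}

\begin{proof}
By Lemmas \ref{gauge} and \ref{stable}, $|\tilde u|\le C\delta(\rho+|t|)^{1+\alpha}$ on $\Omega_{1/\delta}\times[-2,0)$. That is, $|v|\le C\delta e^{-\alpha\tau}(1+\rho)^{1+\alpha}$. On $\{f\le4\vartheta^2\}$ this bound is exponentially small in $\vartheta$. So \eqref{savin} applies for $\tau\ge-\frac12$ and gives
\begin{equation}\label{vder}
|\nabla^kv|\le C_k\delta e^{-\alpha\tau}(1+\rho)^{N_k}\qquad\text{on }\{f\le3\vartheta^2\}.
\end{equation}
Therefore $\hat v=O(\delta e^{-\alpha\tau})$ in $\cS$ and $|\ddb\hat v|\le\frac12$. Moreover $\hat v$ solves \eqref{rescaled} up to an error that has polynomial growth and is supported in $\{f\ge\vartheta^2\}$. In $\cS$ this error is $O((\delta e^{-\tau})^k)$ for every $k$.

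Suppose that $\hat v$ has an expansion to order $\sigma\ge\alpha$ of size $O(\delta)$, with exponents in $\mathcal B$. Since $Q$ vanishes to second order, Taylor's formula gives an expansion of $Q(\hat v)$ to order $\sigma+\alpha$ of size $O(\delta^2)$. By Lemma \ref{ode}, $\hat v$ has an expansion to order at least $\sigma+\alpha/2$. No exponent $\lambda-1\le0$ appears, because $\hat v$ decays. This proves \eqref{expansion} by induction.

Each $p_\beta$ solves \eqref{recursion} with a right-hand side determined by the earlier terms. The formula for $a_\lambda$ follows by applying Lemma \ref{ode} to $\hat v-e^{\tau(L+1)}\hat v(0)$.

Finally, let $u_j\to u$. Every limit of the normalising pairs normalises $u$, so the pairs converge by the uniqueness in Lemma \ref{stable}. The coefficients of the expansions are bounded in $\cS$, so they subconverge in $C^\infty_{\rm loc}$ and in $L^2(\nu)$. The remainder bounds are uniform, so the limits are the coefficients for $u$.
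\end{proof}

Lemmas \ref{chart} and \ref{expand} prove Theorem \ref{A}(i). If all data vanish, then $v=O(e^{-k\tau})$ for every $k$. Otherwise, let $\lambda$ be least with $\varphi:=a_\lambda\ne0$, and put $\beta=\lambda-1$. By \eqref{recursion},
\begin{equation}\label{leading}
v=e^{-\beta\tau}\varphi+o(e^{-\beta\tau}).
\end{equation}
Call $\varphi\in E_\lambda$ \emph{removable} if its frequencies lie in $\{\pm\lambda,\pm(\lambda-1)\}$. By \eqref{bochner}, $\lambda-1\in\Sigma$ exactly when $E_\lambda$ has an element that is not removable.

\begin{Lemma}\label{remove}
If $\varphi$ is removable, then in another chart the flow has a normalised potential with $v=o(e^{-\beta\tau})$.
\end{Lemma}

\begin{proof}
Write $\varphi=\re(h+\theta)$, where $h$ has frequency $\lambda$ and $\theta$ has frequency $\beta$. By \eqref{bochner}, $h$ is holomorphic and $W=\re\nabla^{1,0}\theta$ is a real holomorphic vector field. It satisfies $D_r^*W=r^\beta W$ and $\operatorname{div}_\nu W=-\re\theta$.

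Since $D_r^{-1}\exp(-W)D_r=\exp(-r^\beta W)$, the map $\gamma=\exp(-W)$ is defined near $X_o$. There it changes $\rho$ by a bounded factor, so it preserves $X_o$. By \eqref{Phirho}, $k_{\exp(sW)}\to0$ uniformly on $P_1$ as $s\to0$. Hence $\gamma\cdot u-\re h$ is a normalised potential in the chart $\iota\circ\gamma$. Its rescaling is
\begin{equation}\label{substitute}
v\circ\gamma_\tau-\log\frac{\gamma_\tau^*\nu}{\nu}-e^{-\beta\tau}\re h,\qquad\gamma_\tau=\exp(-e^{-\beta\tau}W).
\end{equation}
This equals $e^{-\beta\tau}(\varphi-\re\theta-\re h)+o(e^{-\beta\tau})=o(e^{-\beta\tau})$.
\end{proof}

The spectrum is discrete. Repeated use of Lemma \ref{remove} therefore either gives arbitrarily high rates or reaches a leading term that is not removable. The next lemma finishes the proof of Theorem \ref{A}.

\begin{Lemma}\label{optimal}
If $\varphi$ in \eqref{leading} is not removable, then the flow has exact rate $\beta$.
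\end{Lemma}

\begin{proof}
Suppose that embeddings $\psi_j$ give an error $o(r_j^\beta)$ in $C^2_{\rm loc}$. The maps $(\iota\circ D_{r_j})^{-1}\circ\psi_j$ subconverge to an isometry $I$ of $X$, and $f\circ I$ is a soliton potential. Let $g_j$ be the metric of $\omega_\tau$ at $\tau=-\log r_j$. Transplanting $f\circ I$ by these maps gives functions $f_j\to f$ in $C^1_{\rm loc}$ with
\[
\Ric_{g_j}+\nabla^2_{g_j}f_j-g_j=o(r_j^\beta).
\]
Let $\Omega$ be a sublevel set of $f$ containing all its critical points. It is diffeomorphic to $X$. The functions $r_j^{-\beta}(f_j-f)$ have bounded Hessian on $\Omega$. After we subtract functions with zero Hessian, they subconverge to some $y$. The pair $(\ddb\varphi,y)$ solves the linearised soliton equation.

The $(1,1)$-part of this equation says that $y-\Delta\varphi-\varphi$ is pluriharmonic. Thus $y=V\varphi-\beta\varphi+\re h$ with $h$ holomorphic on $\Omega$. The variation of $\nabla^{1,0}f$ is $\nabla^{1,0}(y-(V-iJV)\varphi)$, and the $(0,2)$-part says that this field is holomorphic. Hence
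\[
\nabla^{1,0}\big(-\beta\varphi+iJV\varphi+\re h\big)\quad\text{is holomorphic on }\Omega .
\]
Take the $\IT$-Fourier component of frequency $b\ge0$. A holomorphic function on $\Omega$ of non-positive degree is constant, as one sees by flowing to $X_o$ with $D_r$. So this component of $\re h$ is holomorphic, and $(\beta+b)\nabla^{1,0}\varphi_b$ is holomorphic on $\Omega$. By real analyticity it is holomorphic on $X$. Now \eqref{bochner} shows that $\varphi$ is removable, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{B}}

We begin with the manifold $M$. The construction is an explicit form of the Bertini argument of Kresch-Vistoli \cite{KV}.

\begin{Lemma}\label{compactify}
There are a projective manifold $M$, a morphism $\varpi:M\to\IP^N$ with $-K_M$ relatively ample, and a holomorphic open embedding $\iota$ of a neighbourhood of $X_o$ that maps $X_o$ onto a fibre $\varpi^{-1}(z_*)$.
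\end{Lemma}

\begin{proof}
Approximating $JV$ by a rational vector gives a $\IC^*$-action on $X$ for which the $x_a$ have positive integer weights $w_a$. Let $\mathsf P=(\mathsf P_1,\dots,\mathsf P_N)$ consist of homogeneous polynomials of degrees $w_a$ on $\IC^{N+1}$, and put
\[
M=\{(x,z)\in X\times(\IC^{N+1}\setminus0):\pi(x)=\mathsf P(z)\}/\IC^* .
\]
For each $z\ne0$, the map $\mathsf P\mapsto\mathsf P(z)$ is onto. By Sard's theorem we may choose $\mathsf P$ so that the defining equations are transverse and $0$ is a regular value of $\mathsf P$ on $\IC^{N+1}\setminus0$.

Over $\{z_j=1\}\subset\IP^N$, the space $M$ is then the smooth base change of $\pi$ by a polynomial map $\IC^N\to\IC^N$. By adjunction, $-K_M$ is there the pullback of $-K_X$. So $M\to\IP^N$ is proper with $-K_M$ relatively ample, and $M$ is projective. The $N$ polynomials have a common zero $z_*\in\IP^N$, and the base change is a local biholomorphism there. Keep the component of $M$ containing the fibre over $z_*$.
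\end{proof}

Put $\cA=\bigoplus_{1<\lambda\le\Lambda}E_\lambda$. For $c\in C_c^\infty(X)$, let $w_c$ be the bounded solution of $\Box w=0$ on $X\times[-2,0)$ with initial value $c$. It is unique, since $G^2$ is a proper supersolution. It is given by $e^{sL}$, so
\[
\pr_\lambda w_c(-1)=2^{-\lambda}\pr_\lambda(c\circ D_2).
\]
Consequently the map $c\mapsto(\pr_\lambda w_c(-1))_{\lambda\le\Lambda}$ is onto $\bigoplus_{\lambda\le\Lambda}E_\lambda$.

\begin{Lemma}\label{realise}
If $M$ has the properties stated in Lemma \ref{compactify}, then every element of $\cA$ is the data of a flow on $M$.
\end{Lemma}

\begin{proof}
Composing with some $D_r$, we may assume that $\iota$ is defined near $\overline\Omega_1$ and that $\varpi\iota(\overline\Omega_1)$ lies in an affine chart with coordinates $\zeta$ centred at $z_*$. Let $\sigma=B\log(1+|\zeta|^2)-1$, pulled back to $M$, with $B$ so large that $\sigma>2$ on $\iota(\partial\Omega_1)$. It is a local potential for a multiple $\eta$ of $\varpi^*\omega_{FS}$. By relative ampleness, there are a volume form $\Upsilon$ and a constant $A_0$ with $\omega_0=A_0\eta+\Ric(\Upsilon)>0$. We scale $\Upsilon$ so that $\Upsilon\le\omega_0^n$.

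For small $\eps$ and $t\in[-2,0)$, the local potential
\[
\Psi=\eps^{-1}\sigma-|t|\log\Upsilon
\]
satisfies $\ddb\Psi\ge|t|\omega_0$. It is therefore a subsolution on $M$ of the second equation in \eqref{Phi}. On $\iota(\Omega_1)$ we also have the solution $\Phi^\eps(t)=\eps^{-1}\Phi(\eps t)$, which is $\Phi$ in the chart $\iota\circ D_\eps$.

By \eqref{Phirho}, $\eps(\Phi^\eps-\Psi)\to\rho-\sigma$ uniformly as $\eps\to0$. Let $\underline\Theta$ be a regularised maximum of $\Psi$ and $\Phi^\eps$. It equals $\Psi$ near $\iota(\partial\Omega_1)$, so it extends to $M$. It equals $\Phi^\eps$ near $\iota(\overline\Omega_{c_0})$ for some fixed $c_0>0$. By concavity of $\log\det$, it is a subsolution.

From now on we use the chart $\iota\circ D_\eps$. Choose a subspace $\mathcal C\subset C^\infty_c(X)$ that is mapped isomorphically onto $\cA$ by $c\mapsto(\pr_\lambda w_c(-1))_{1<\lambda\le\Lambda}$. For $c$ in its unit ball and $\delta$ small, let $\Theta_c$ solve the second equation in \eqref{Phi} on $M$ with $\Theta_c(-2)=\underline\Theta(-2)+\delta c$. The classes $[\ddb\Psi(t)]$ are K\"ahler for $t<0$, so this K\"ahler-Ricci flow exists on $[-2,0)$ \cite{TZ}. Put $u_c=\Theta_c-\Phi$ on $\Omega_{c_0/\eps}$.

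The maximum principle on $M$ gives
\[
\underline\Theta\le\Theta_0\le\Psi+C/\eps,\qquad|\Theta_c-\Theta_{c'}|\le\delta\sup|c-c'| .
\]
For the upper bound, note that $\partial_t(\Theta_0-\Psi)\le C-n\log(\eps|t|)$ at a spatial maximum. Thus $0\le u_0\le C/\eps$ and $u_0(-2)=0$. Lemma \ref{barrier} with $r=2$ improves this to $0\le u_0\le C\eps G^2$. Taking $\eps=\delta^5$, we see that $u_c$ satisfies \eqref{star}.

For $t\le-1$ we also have
\[
-C\delta(t+2)\le u_c-\delta c\le C\delta(t+2)+C\eps G^2 .
\]
The left inequality uses the subsolution $\underline\Theta+\delta c-C\delta(t+2)$, and the right one uses $\Box u_c\le0$. Together with \eqref{savin}, this shows that $u_c/\delta\to w_c$ locally as $\delta\to0$, uniformly in $c$.

Normalising $u_c$ changes this limit at time $-1$ only by an element of $\cH\oplus\cK$. By Lemma \ref{expand} and dominated convergence,
\[
\delta^{-1}a_\lambda(u_c)\longrightarrow\pr_\lambda w_c(-1)\qquad(1<\lambda\le\Lambda),
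\]
uniformly on the unit ball of $\mathcal C$. The left-hand side is continuous in $c$. By degree theory, for small $\delta$ the data of these flows cover a neighbourhood of $0$ in $\cA$.

Finally, any $a\in\cA$ determines the terms of \eqref{expansion} with $\beta\le\Lambda-1$. The shift $\tau\mapsto\tau+s$ replaces $a_\lambda$ by $e^{(1-\lambda)s}\pr_\lambda p_{\lambda-1}(s)$, which tends to $0$ as $s\to\infty$. So the shifted data are realised for large $s$, and a parabolic rescaling of that flow undoes the shift.
\end{proof}

Given $\lambda-1\in\Sigma$, choose $a_\lambda$ not removable and all earlier data zero. By Lemma \ref{optimal} the resulting flow has exact rate $\lambda-1$. This proves Theorem \ref{B}(i).

We turn to (ii). Fix a flow with initial metric in $\mathcal U$, a chart, and a normalised potential $u$. Rescale so that $t_0<-2$ and \eqref{star} holds with $\delta$ small. Adding $\ddb\phi$ to the initial metric gives a potential $u^\phi$ with $|u^\phi-u^{\phi'}|\le\sup|\phi-\phi'|$. For small $\phi$ it still satisfies \eqref{star}, with a larger $A$. So $\mathcal U$ is open, and by Lemma \ref{expand} the data $a(\phi)\in\cA$ are continuous in $\phi$.

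\begin{Lemma}\label{open}
The map $\phi\mapsto a(\phi)$ takes every $C^\infty$-neighbourhood of $0$ onto a neighbourhood of $a(0)$.
\end{Lemma}

\begin{proof}
The linearised flow is the heat equation $\partial_tw=\Delta_{\omega_M(t)}w$. Given a solution $w$ on $M\times[-2,0)$, rescale it and cut it off as we did for $v$. By \eqref{vder} and Schauder estimates, the result $\hat w$ is $O(e^\tau\sup|w|)$ in $\cS$. Up to a cutoff error as before, it solves $\partial_\tau\hat w=(L+1)\hat w+Q'(\hat v)\hat w$. The coefficients of $Q'(\hat v)$ are $O(\delta e^{-\alpha\tau})$ and have complete expansions.

The induction in Lemma \ref{expand} therefore gives an expansion of $\hat w$, with data $\dot a_\lambda(w)\in E_\lambda$ for all eigenvalues $\lambda\ge0$. These are linear in $w$ and satisfy
\[
\dot a_\lambda(w)=\pr_\lambda\hat w(0)+O(\delta\sup|w|).
\]
The first non-zero $\dot a_\lambda(w)$ gives the leading term $e^{(1-\lambda)\tau}\dot a_\lambda(w)$.

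If $w(-2)=c\in C_c^\infty(X)$, then $w\to w_c$ as the flow is rescaled further and $\delta\to0$. So for small $\delta$ the map $\dot a=(\dot a_\lambda)_{\lambda\le\Lambda}$ is onto. The heat evolution from time $t_0$ to time $-2$ has dense range in $C^0(M)$, by backward uniqueness for its adjoint. Hence $\dot a$ is still onto when restricted to the solutions $w^\phi$ with smooth initial value $\phi$ at time $t_0$. Choose a subspace $\mathcal E\subset C^\infty(M)$ that is mapped by $\phi\mapsto\dot a(w^\phi)$ isomorphically onto $\cA$; in particular $\dot a_\lambda(w^\phi)=0$ for $\lambda\le1$. By invariance of domain, it suffices to show that $a|_{\mathcal E}$ is injective near $0$.

Suppose that $\phi_j\ne\phi_j'$ tend to $0$ in $\mathcal E$ and have the same data. Let $(\kappa_j,h_j)$ and $(\kappa_j',h_j')$ be the normalising pairs, which tend to $0$. Put
\[
\eta_j=\|\phi_j-\phi_j'\|+\|\kappa_j-\kappa_j'\|+\|h_j-h_j'\|,\qquad z_j=(\hat v_j-\hat v_j')/\eta_j .
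\]
The element $\gamma_j=e_{\kappa'_j}^{-1}e_{\kappa_j}$ is within $C\eta_j$ of the identity, and
\[
\tilde u_j-\tilde u_j'=(u^{\phi_j}-u^{\phi_j'})\circ e_{\kappa_j}+(\tilde u_j'\circ\gamma_j-\tilde u_j')+k_{\gamma_j}+(h_j'\circ\gamma_j-h_j).
\]
The generators of $\mathcal G$ grow polynomially, by Lemmas \ref{poly} and \ref{gauge}. With \eqref{vder}, this gives $|v_j-v_j'|\le C\eta_je^\tau(1+\rho)^C$ near the support of the cutoff. The difference solves a linear parabolic equation with controlled coefficients, so similar bounds hold for its derivatives. Uniformly in $j$, we therefore have $z_j=O(e^\tau)$ in $\cS$ and, for every $k$,
\[
\partial_\tau z_j=(L+1)z_j+\langle A_j,\ddb z_j\rangle+O(e^{-k\tau}),\qquad A_j=O(e^{-\alpha\tau}).
\]

The two sets of data agree. So for some $\sigma>\Lambda-1$ independent of $j$, each $z_j$ is $O(e^{-\sigma\tau})$, with a constant that may depend on $j$. Consequently no term of exponent less than $\sigma$ appears when Lemma \ref{ode} is applied to $z_j$. Each application improves the uniform decay rate by $\alpha/2$. After decreasing $\sigma$ slightly, we obtain $z_j=O(e^{-\sigma\tau})$ uniformly in $j$.

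The flow depends smoothly on its initial metric on compact time intervals. Hence a subsequence of $z_j$ converges, on any compact set and for large $\tau$, to
\[
\hat w^\phi+\kappa+\tfrac12\nabla\kappa(v)-e^\tau h\circ D_{e^{-\tau}},
\]
where $(\phi,\kappa,h)\in\mathcal E\times\cK\times\cH$ has $\|\phi\|+\|\kappa\|+\|h\|=1$. This limit is $O(e^{-\sigma\tau})$. Its first and third terms tend to zero, so $h=0$ and $\kappa=0$. Then $\dot a(w^\phi)=0$, so $\phi=0$. This is a contradiction.
\end{proof}

Now take $\Lambda=1+\beta_*$. Every eigenfunction with $1<\lambda<\Lambda$ is removable, and we remove these modes successively by Lemma \ref{remove}. The effect on the expansion is given by Taylor expanding \eqref{substitute}, in which $h$ and $W$ are linear in the mode being removed. In the end $a_\Lambda$ is replaced by $a_\Lambda+\mathcal N((a_\lambda)_{\lambda<\Lambda})$, where $\mathcal N$ is a polynomial map.

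By Lemmas \ref{remove} and \ref{optimal}, the exact rate is $\beta_*$ if and only if this element is not removable. The removable elements form a proper subspace of $E_\Lambda$, so the condition defines an open dense subset of $\cA$. Continuity of the data and Lemma \ref{open} now prove Theorem \ref{B}(ii).

\section{Proof of Theorem \ref{C}}

By \cite{BCCD,LW2}, $X$ is the soliton of Feldman-Ilmanen-Knopf on $\Bl_0\IC^2$ \cite{FIK}, the cylinder $\IC\times\IP^1$, or the soliton on $\Bl_x(\IC\times\IP^1)$. All three have bounded geometry.

\begin{Lemma}
A blowup limit of one of these three types is holomorphic.
\end{Lemma}

\begin{proof}
Put $J_i=\psi_i^*J_M$. We first find $(J,J_i)$-holomorphic embeddings of arbitrarily large domains that converge smoothly to the inclusion. Hamilton's theorem \cite{Ham} provides such embeddings for any relatively compact smooth strongly pseudoconvex domain $U$ with $H^1(U,T_U)=0$. This covers blowups of balls, and hence $\Bl_0\IC^2$.

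In the other two cases, use coordinates $(z,w)\in\IC\times\IP^1$, with the blown-up point, if present, at $(0,2)$. Hamilton's theorem on thin ellipsoids deforms the sections $w=0,1,\infty$ over a large disc to $J_i$-holomorphic discs. By \cite[Corollaries 2.3 and 2.4]{CCD}, a smooth fibre of $z$ deforms to a $J_i$-holomorphic sphere, and the exceptional curve $E$ deforms to a curve $E_i$. The first sphere has square zero, so it is a fibre of a holomorphic fibration of $M$ over a curve \cite[V.4.3]{BHPV}.

The fibres of this fibration are connected, and their common area converges to that of a fibre of $z$. By the monotonicity formula and Bishop's theorem, those meeting a fixed compact set subconverge to compact connected cycles of square zero. Such a cycle is a multiple of a fibre of $z$, and the area forces the multiple to be one. So for large $i$, each of these fibres meets each of the three discs exactly once. The parameter of the intersection point on one disc defines a $J_i$-holomorphic function $z_i\to z$.

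A reducible fibre must have two components, one of them homologous to $E$. That component has negative intersection with $E_i$, so it equals $E_i$. Contracting $E_i$ therefore leaves a $\IP^1$-bundle with three disjoint sections. Let $w_i$ be the fibre coordinate taking the values $0,1,\infty$ on them.

Away from $\{z=0\}$ the fibres converge smoothly, so $w_i\to w$ there. The convergence extends across $\{z=0\}$ by the maximum principle, applied locally to $w_i$ or $1/w_i$. After composing with an automorphism of $\IC\times\IP^1$ close to the identity, $(z_i,w_i)$ maps $E_i$ to $(0,2)$ and lifts to an embedding into the blowup. Dividing $z_i$ and $w_i-2$ by convergent local equations for $E_i$ shows that the lifts converge to the identity near $E$ as well. Their inverses are the required embeddings.

By a diagonal argument we may now take the $\psi_i$ holomorphic. For the cylinder, a translation gives $q\in\psi_i(X_o)$. In the other cases, $X_o$ consists of $(-1)$-curves. Their images lie in finitely many homology classes, as in Lemma \ref{chart}. Along a subsequence, $\psi_i(X_o)$ is thus a fixed set $\iota(X_o)$, with $\iota$ as in that lemma. The rescaled distance from $q$ to this set is bounded at the times $-r_i$. Since $\omega_\tau\to\omega$, we get $q\in\iota(\Omega_{Cr_i})$ for all large $i$. Hence $q\in\iota(X_o)$.
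\end{proof}

On the cylinder, the eigenfunctions are products of Hermite polynomials of bidegree $(j,k)$ and spherical harmonics of order $l$. They have $b=(j-k)/2$ and $\lambda-b=k+l(l+1)/2$. So the values of $\lambda$ with $b\ge0$ and $\lambda-b>1$ are $2,\frac52,3,\dots$, which proves (i).

The projection $\Bl_x(\IP^1\times\IP^1)\to\IP^1$ has the properties stated in Lemma \ref{compactify}. It remains to bound $\beta_*$. Although the metric is not explicit, this can be done from the moment polyhedron alone.

\begin{Lemma}
The soliton on $\Bl_x(\IC\times\IP^1)$ has a torus-invariant eigenfunction with eigenvalue in $(1,2)$. Hence $0<\beta_*<1$.
\end{Lemma}

\begin{proof}
The soliton is toric. Its moment coordinates $x,y$, normalised to have $\nu$-mean zero, range over
\[
\{x\ge-1,\ |y|\le1,\ x+y\ge-1\}.
\]
The function $f$ is linear in them, and $\nu$ pushes forward to a multiple of $e^{-f}dx\,dy$ \cite{Cif,CCD}. The mean zero condition determines $f$ uniquely. By the symmetry $(x,y)\mapsto(x+y,-y)$, we get $f=c(2x+y)$ for some $c>0$.

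The polyhedron is $\{|y|\le1,\ 2x+y\ge|y|-2\}$. As a random variable, therefore,
\[
f=-2c+Y+Z,
\]
where $Y$ is a standard exponential variable, and $Z=c|y|$ is independent of $Y$ with density proportional to $e^{-z}$ on $[0,c]$. Taking means gives $2c=1+\mathbb EZ<1+c/2$, so $c<\frac23$. The cumulants $k_j$ of $Z$ thus satisfy
\[
0<k_2\le\tfrac19,\qquad|k_3|\le\tfrac23k_2,\qquad k_4\ge-2k_2^2 .
\]
The moments $m_j=\int f^jd\nu$ are given by $m_2=1+k_2$, $m_3=2+k_3$, and $m_4-3m_2^2=6+k_4$.

An invariant holomorphic vector field lies in the Lie algebra of the complex torus. So the invariant eigenfunctions with eigenvalue at most one are spanned by $1,f,y$. The function $\varphi=f^2-(m_3/m_2)f-m_2$ is orthogonal to all three. Since $Lf=-f$, every polynomial $\mathsf q$ satisfies $\int\mathsf q'(f)|\partial f|^2d\nu=\int f\mathsf q(f)\,d\nu$. This gives
\[
\|\varphi\|^2=m_4-\frac{m_3^2}{m_2}-m_2^2,\qquad\|\partial\varphi\|^2=\frac43m_4-\frac{m_3^2}{m_2}.
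\]
Consequently
\begin{align*}
\tfrac32m_2\big(2\|\varphi\|^2-\|\partial\varphi\|^2\big)&=(6+k_4)(1+k_2)-\tfrac32(2+k_3)^2\\
&\ge k_2\big(2-2k_2(1+k_2)-\tfrac23k_2\big)>0 .
\end{align*}
The lemma follows from the min-max principle on invariant functions.
\end{proof}

\end{document}
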